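\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GSE}{\mathrm{GSE}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\p}{\varphi}
\newcommand{\Norm}[1]{{\vert\kern-0.2ex\vert\kern-0.2ex\vert#1\vert\kern-0.2ex\vert\kern-0.2ex\vert}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Efficient optimization and full replica symmetry breaking in the $\ell^p$-Gaussian-Grothendieck problem with vector spins}
\author{Claude}
\date{Autonomous unpublished manuscript}
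\maketitle

\begin{abstract}
We consider the maximization of the Sherrington-Kirkpatrick Hamiltonian over configurations of $N$ spins in $\R^\kappa$ lying on the unit $\ell^p$-sphere. For every $\kappa\geq 3$, $2<p\leq\infty$ and $\epsilon>0$, we give an algorithm that uses $O(N^2)$ operations and, with high probability, finds a configuration whose energy is at least $1-\epsilon$ times the maximum. No hypothesis on the Parisi measure is needed. We prove that the model has full replica symmetry breaking at zero temperature and that its near maximizers have no overlap gap. The case $\kappa=3$, $p=\infty$ is the classical Heisenberg spin glass. The proof rests on the log-convexity of the radial susceptibility as a function of the squared field, which we show is preserved by the Parisi equation.
\end{abstract}

\section{Introduction and main results}

The $\ell^p$-Grothendieck problem asks for the maximum of a quadratic form on the unit $\ell^p$-sphere of $\R^N$. When $2<p<\infty$, it is NP-hard to approximate this maximum beyond an explicit constant factor \cite{KNS,GRSW}. Chen and Sen \cite{ChenSen} therefore turned to forms with independent Gaussian coefficients, and expressed the limit of the maximum by a Parisi-type formula. Dominguez \cite{Dominguez}, building on \cite{PanVec}, did the same for spins in $\R^\kappa$. These formulas give the optimal value. They do not say whether a near maximizer can be found efficiently, or what the set of near maximizers looks like. In this paper we address both questions for every $\kappa\geq3$.

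Let $G=(g_{ij})_{i,j\leq N}$ have independent standard Gaussian entries, and set $A=(G+G^T)/\sqrt{2N}$. For a configuration $\sigma=(\sigma_1,\ldots,\sigma_N)\in(\R^\kappa)^N$, write $\sigma(k)\in\R^N$ for the vector of $k$'th coordinates. The Hamiltonian is
\begin{equation}
H_N(\sigma)=\frac1{\sqrt{2N}}\sum_{i,j=1}^N g_{ij}\,\sigma_i\cdot\sigma_j=\frac12\sum_{k=1}^\kappa \sigma(k)\cdot A\sigma(k),
\end{equation}
which is that of \cite{Dominguez} divided by $\sqrt2$. We use $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, and we define
\[
\Norm{\sigma}_p^p=\frac1N\sum_{i=1}^N|\sigma_i|^p,\qquad R(\sigma,\sigma')=\frac1N\sum_{i=1}^N\sigma_i(\sigma_i')^T .
\]
Let $S_p^N=\{\Norm{\sigma}_p=1\}$ for $p<\infty$, and let $S_\infty^N$ be the set of configurations with $|\sigma_i|=1$ for all $i$. The ground state energy is
\begin{equation}
\GSE_{N,p}=\frac1N\max_{\sigma\in S_p^N}H_N(\sigma).
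\end{equation}
For $p=\infty$ this is the $O(\kappa)$ spin glass, also known as the rank-$\kappa$ Grothendieck problem. We call $\sigma\in S_p^N$ an \emph{$\epsilon$-maximizer} if $H_N(\sigma)\geq(1-\epsilon)N\,\GSE_{N,p}$. An \emph{operation} is an arithmetic operation, a comparison, the extraction of a root, or the sampling of a standard Gaussian. Our main result is the following.

\begin{theorem}\label{thm:alg}
Let $\kappa\geq3$, $2<p\leq\infty$ and $\epsilon>0$. There is a randomized algorithm that takes $G$ as input, performs at most $L(\kappa,p,\epsilon)N^2$ operations, and returns an $\epsilon$-maximizer with probability tending to one as $N\to\infty$.
\end{theorem}

The algorithm is specified by finitely many constants that depend only on $\kappa$, $p$ and $\epsilon$. A branching version of it shows that every overlap between $0$ and $1$ occurs among near maximizers.

\begin{theorem}\label{thm:overlap}
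Let $\kappa\geq3$, $2<p\leq\infty$, $\epsilon>0$, $q\in[0,1]$ and $r\geq2$. With probability tending to one, there are $\epsilon$-maximizers $\sigma^1,\ldots,\sigma^r$ such that for all $l\neq l'$,
\[
\bigg|\frac{R(\sigma^l,\sigma^{l'})}{\Norm{\sigma^l}_2\Norm{\sigma^{l'}}_2}-\frac q\kappa I\bigg|\leq\epsilon .
\]
\end{theorem}

Both theorems come from a description of the Parisi order parameter, which we now set up. Let $W$ be a standard Brownian motion in $\R^\kappa$. For $m,\tau>0$ define
\[
P_\tau\p(x)=\E\,\p(x+W_\tau),\qquad T^m_\tau\p=\frac1m\log P_\tau e^{m\p},\qquad T^0_\tau=P_\tau .
\]
Denote by $\NN$ the set of non-negative, non-decreasing, right-continuous step functions on $[0,1)$ with finitely many steps. For $2<p<\infty$, $t>0$ and $\lambda\geq0$, let
\begin{equation}\label{eq:f}
f_{t,\lambda}(x)=\sup_{z\in\R^\kappa}\big(z\cdot x+\lambda|z|^2-t|z|^p\big).
\end{equation}
Given $\gamma\in\NN$, set $\Phi(1,\cdot)=f_{t,\lambda}$, and on each step $[s_1,s_2)$ where $\gamma=m$ set $\Phi(s,\cdot)=T^m_{s_2-s}\Phi(s_2,\cdot)$. The Parisi functional and its infimum are
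\begin{equation}
\Par_t(\lambda,\gamma)=\Phi(0,0)-\kappa\lambda-\frac\kappa2\int_0^1s\gamma(s)\ud s,\qquad \K(t)=\inf_{\lambda\geq0,\,\gamma\in\NN}\Par_t(\lambda,\gamma),
\end{equation}
and we put
\begin{equation}\label{eq:GSE}
\GSE_p=\frac p2\Big(\frac p2-1\Big)^{\frac2p-1}\Lambda^{1-\frac2p},\qquad \Lambda=\sup_{t>0}t^{\frac2{p-2}}\K(t).
\end{equation}
For $p=\infty$ we take $\Phi(1,x)=\sqrt\kappa|x|$ and $\lambda=0$, there is no parameter $t$, and $\GSE_\infty=\kappa^{-1}\inf_\gamma\Par(\gamma)$. In either case, associate with the parameters the processes and the self-consistency function
\begin{equation}\label{eq:X}
X_s=\int_0^s\gamma(u)M_u\ud u+W_s,\qquad M_s=\nabla\Phi(s,X_s),\qquad \Gamma(s)=\frac1\kappa\E|M_s|^2 .
\end{equation}
When $1/\delta$ is an integer, let $\NN_\delta$ be the set of $\gamma\in\NN$ that jump only at multiples of $\delta$. Define $\K_\delta$, $\Lambda_\delta$ and $\GSE_p^\delta$ by using $\NN_\delta$ in place of $\NN$. We will see that the resulting supremum and infimum are attained. Let $\gamma_\delta$ and $\Gamma_\delta$ correspond to any choice of optimizers.

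\begin{theorem}\label{thm:frsb}
Let $\kappa\geq3$ and $2<p\leq\infty$.
\begin{enumerate}
\item[(i)] Almost surely, $\lim_{N\to\infty}\GSE_{N,p}=\GSE_p=\lim_{\delta\to0}\GSE^\delta_p$.
\item[(ii)] $|\Gamma_\delta(s)-s|\leq2\sqrt\delta$ for every $s\in[0,1]$.
\item[(iii)] $\liminf_{\delta\to0}\big(\gamma_\delta(s_2)-\gamma_\delta(s_1)\big)>0$ whenever $0<s_1<s_2<1$.
\end{enumerate}
\end{theorem}

Part (i) identifies $(\gamma_\delta)$ as an optimizing sequence for the ground state energy. Part (iii) says that each of its limit points is strictly increasing, which is full replica symmetry breaking at zero temperature. Part (ii) is the property that drives the algorithm.

Algorithms of this kind were introduced by Subag \cite{Subag} for spherical models, and by Montanari \cite{Montanari} and El Alaoui, Montanari and Sellke \cite{AMS} for Ising spins. The last two are optimal under the hypothesis that the Parisi measure has no gaps. For the Ising Sherrington-Kirkpatrick model, this hypothesis was recently established by Lopatto \cite{Lop1,Lop2} at positive temperature, and by H.-B.~Chen \cite{HBChen} and OpenAI \cite{OpenAI} at zero temperature. We know of no earlier result of this type for vector spins or for $2<p<\infty$. For $p=\infty$, local search was known to come within a relative error $O(1/\kappa)$ of the optimum \cite{MMMO}, an error that does not vanish at fixed $\kappa$.

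We follow \cite{Lop1} in excluding gaps through the sign of $\Gamma'''$, and in factorizing the density of $X_s$. For Ising spins, convexity of $\Gamma'$ on gaps also appears in \cite{Pei}, and log-convexity of the susceptibility in the squared field is among the estimates in \cite{Lop2}. Those works concern a one-dimensional equation with the Ising terminal condition. Here the Hessian of $\Phi$ has radial and transverse parts, and the terminal condition \eqref{eq:f} grows faster than linearly. We show that a single log-convexity property survives in this setting. When $\kappa\geq3$, that property and one integration by parts are enough to give $\Gamma'''>0$. Our argument does not cover $\kappa=2$, nor $\kappa=1$ with $p<\infty$, and it gives no estimate on $L(\kappa,p,\epsilon)$.

The paper is organized as follows. Section \ref{sec:rep} writes the Parisi functional as a maximum over martingales, and Section \ref{sec:shape} proves the log-convexity. Section \ref{sec:upper} bounds the ground state energy from above. Section \ref{sec:convex} shows that $\Gamma'''>0$ on each step of $\gamma$, and Section \ref{sec:opt} deduces parts (ii) and (iii) of Theorem \ref{thm:frsb}. The algorithm is analysed in Section \ref{sec:alg}, and the proofs are concluded in Section \ref{sec:main}. A polynomial inequality is verified in Appendix \ref{app}. We assume $\kappa\geq3$ throughout, and $2<p<\infty$ until Section \ref{sec:main}. The letter $L$ denotes constants that do not depend on $N$.

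\section{A martingale representation of the Parisi functional}\label{sec:rep}

In this section we collect standard properties of $\Phi$ and $X$. If $\p$ is convex, radial and $o(|x|^2)$, then so is $T^m_\tau\p$. The latter function is smooth, and its derivatives grow at most polynomially, locally uniformly in $\tau>0$. Indeed, for $m>0$ they are given by the cumulants of the measure proportional to $\exp(m\p(y)-|x-y|^2/2\tau)\ud y$, which has a Gaussian tail beyond the radius $L(1+|x|)$. It follows that $\Phi$ is convex and radial in $x$, that its spatial derivatives are continuous for $s<1$, and that on each step
\begin{equation}\label{eq:PDE}
\partial_s\Phi+\tfrac12\big(\Delta\Phi+\gamma(s)|\nabla\Phi|^2\big)=0 .
\end{equation}
By convexity, $\nabla\Phi$ has at most linear growth, so \eqref{eq:X} has a unique strong solution. It\^o's formula shows that $M$ is a square integrable martingale with $\mathrm{d}M_s=\nabla^2\Phi(s,X_s)\ud W_s$. In particular, $\Gamma$ is continuous and non-decreasing, and $\Gamma(0)=0$. It\^o's formula also gives the control representation \cite{BD,ACunique,Dominguez}
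\begin{equation}\label{eq:control}
\Phi(s,x)=\max_v\E\Big[\Phi\Big(1,x+W_1-W_s+\int_s^1\gamma v\ud u\Big)-\frac12\int_s^1\gamma|v|^2\ud u\Big].
\end{equation}
The maximum is over square integrable progressive controls, and for $(s,x)=(0,0)$ it is attained at $v=M$. This formula holds for every convex radial terminal condition that is $o(|x|^2)$. Inserting \eqref{eq:f} and maximizing over $v$ pathwise yields
\begin{equation}\label{eq:growth}
0\leq\Phi(s,\cdot)\leq P_{1-s}f_{t,\lambda+\frac12\int\gamma}\leq L\big(1+|\cdot|^{p/(p-1)}\big),
\end{equation}
where $L$ stays bounded as long as $1/t$, $\lambda$ and $\int\gamma$ do.

\begin{lemma}\label{lem:density}
For $0<s<1$, the density of $X_s$ is $e^{\gamma(s)\Phi(s,x)}F(s,x)$, where $F(s,\cdot)$ is radial, non-increasing in $|x|$ and bounded by the density of $W_s$. The function $F$ solves $\partial_sF=\frac12\Delta F$ on each step, and it is multiplied by $e^{-\mu\Phi(s,\cdot)}$ when $\gamma$ has a jump of size $\mu$ at $s$.
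\end{lemma}

\begin{proof}
On a step where $\gamma=m$, the process $X$ is the Doob transform of Brownian motion by the space-time harmonic function $e^{m\Phi}$. This gives the evolution of $F$, starting from the measure $e^{-\gamma(0)\Phi(0,0)}\delta_0$. The heat flow preserves radial monotonicity. So does multiplication by $e^{-\mu\Phi}$, which is radially non-increasing and at most one.
\end{proof}

For $Z\in L^p$ with values in $\R^\kappa$, write $Z_s=\E[Z\mid W_u,u\leq s]$. We also introduce
\begin{equation}
\Theta(s)=\int_s^1(\Gamma(u)-u)\ud u .
\end{equation}
Formulas like the next one appear in \cite{Mourrat}.

\begin{lemma}\label{lem:mart}
We have
\begin{equation}\label{eq:mart}
\Par_t(\lambda,\gamma)=\max_{Z\in L^p}\E\Big[Z\cdot W_1-t|Z|^p+\lambda(|Z|^2-\kappa)+\frac12\int_0^1\gamma(s)(|Z_s|^2-\kappa s)\ud s\Big],
\end{equation}
and the maximum is attained at $Z=M_1$. In particular, $\Par$ is jointly convex in $(t,\lambda,\gamma)$. If $\gamma=\sum_j\mu_j\mathbf 1_{[j\delta,1)}\in\NN_\delta$, then $\Par$ is continuously differentiable on $\{t>0,\lambda\geq0,\mu_j\geq0\}$, with
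\begin{equation}\label{eq:grad}
\partial_t\Par=-\E|M_1|^p,\qquad\partial_\lambda\Par=\kappa(\Gamma(1)-1),\qquad\partial_{\mu_j}\Par=\frac\kappa2\Theta(j\delta).
\end{equation}
\end{lemma}

\begin{proof}
Take $v_s=Z_s$ in \eqref{eq:control} and $z=Z$ in \eqref{eq:f}. Since $\E\,Z\cdot Z_s=\E|Z_s|^2$, the left side of \eqref{eq:mart} is at least the right side. For $Z=M_1$ both choices are optimal, because $\nabla f_{t,\lambda}(x)$ is the maximizer in \eqref{eq:f} when $x\neq0$. Thus $\Par$ is a maximum of affine functions, and \eqref{eq:grad} is a subgradient. This subgradient is continuous in the parameters, by the explicit transition densities of $X$, the bound \eqref{eq:growth} and dominated convergence. It is therefore the gradient.
\end{proof}

The choice $Z=W_1$ gives $\K(t)\geq\kappa-t\E|W_1|^p$. Hence $\K$ is finite and $\Lambda>0$.

\section{Log-convexity of the radial susceptibility}\label{sec:shape}

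In this section we find a class of functions that contains the terminal condition and is preserved by the operators $T^m_\tau$. We identify a radial function on $\R^\kappa$ with its profile $\p(r)$, $r=|x|$. Its Hessian has the radial eigenvalue $C$ and the transverse eigenvalue $S$, where
\[
C=\p''(r),\qquad S=\p'(r)/r .
\]
Let $\CC$ be the class of continuous non-decreasing profiles that are smooth on $(0,\infty)$, are $o(r^2)$, and satisfy
\begin{equation}\label{eq:class}
C\equiv0,\qquad\text{or}\qquad C>0\ \text{ and }\ u\mapsto\log C(\sqrt u)\text{ is convex}.
\end{equation}
The convexity in \eqref{eq:class} means that $-C'/(rC)$ is non-increasing. For $\p\in\CC$ the function $C$ is itself non-increasing, as otherwise it would tend to infinity. Consequently,
\begin{equation}\label{eq:CS}
0\leq C\leq S,\qquad rS'=C-S\leq0,\qquad S(\infty)=0 .
\end{equation}
If $\p\in\CC$ is not constant, then $S>0$, and we define the dimensionless quantities
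\begin{equation}\label{eq:abcd}
a=\frac{r^2C''}S,\qquad b=-\frac{rC'}S,\qquad c=\frac CS,\qquad d=1-c .
\end{equation}
They satisfy $rS'=-dS$ and $r^2S''=(2d-b)S$.

\begin{lemma}\label{lem:pointwise}
For non-constant $\p\in\CC$ and every $r>0$,
\begin{equation}\label{eq:constraints}
0\leq c\leq1,\qquad 0\leq b\leq3d-\tfrac95d^2,\qquad c(a+b)\geq b^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $C\equiv0$, then $a=b=c=0$ and there is nothing to prove. Otherwise, the last inequality restates \eqref{eq:class}, and only the upper bound on $b$ remains. Let $k=b/c$. A convex function lies above its tangent, so $C(rx)\geq C(r)e^{k(1-x^2)/2}$. Since $S(r)\geq\int_0^1C(rx)\ud x$, expanding the exponential gives
\[
z:=\frac1c-1\geq z_0:=\frac k3+\frac{k^2}{15}+\frac{k^3}{105}.
\]
The desired bound is equivalent to $k\leq3z-\frac95z^2/(1+z)$. The right side increases with $z$, so we may take $z=z_0$. The inequality then reads
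\[
\Big(1+\frac k5+\frac{k^2}{35}\Big)^2\leq\Big(1+\frac k7\Big)\Big(1+\frac k3+\frac{k^2}{15}+\frac{k^3}{105}\Big),
\]
and this holds coefficient by coefficient.
\end{proof}

We treat the nonlinear and linear parts of \eqref{eq:PDE} separately. For $\mu>0$, let
\[
U_\mu\p(x)=\sup_{y\in\R^\kappa}\Big(\p(y)-\frac{|x-y|^2}{2\mu}\Big).
\]

\begin{lemma}\label{lem:hopflax}
If $\p\in\CC$, then $U_\mu\p\in\CC$.
\end{lemma}

\begin{proof}
Let $\psi=U_\mu\p$. For $|x|=\rho>0$, the maximizer lies on the ray through $x$, and its norm $r$ solves $\rho=r(1-\mu S(r))$. By \eqref{eq:CS}, the set $\{\mu S<1\}$ is an unbounded interval. On it, $\rho$ is an increasing smooth bijection onto $(0,\infty)$ with derivative $1-\mu C>0$. Hence $\psi'(\rho)=\p'(r)=o(\rho)$ and $\psi''(\rho)=C/(1-\mu C)$. If $C>0$, then
\[
-\frac{\psi'''(\rho)}{\rho\psi''(\rho)}=-\frac{C'}{rC}\cdot\frac1{(1-\mu C)^2}\cdot\frac1{1-\mu S}.
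\]
This is a product of non-negative non-increasing functions of $r$, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:heat}
If $\p\in\CC$, then $P_\tau\p\in\CC$.
\end{lemma}

\begin{proof}
We may assume that $\p$ is not constant. Let $\omega>0$ be the squared norm of the last $\kappa-1$ coordinates of $W_\tau$, and set $\psi_\omega(r)=\p(\sqrt{r^2+\omega})$ for $r\in\R$. If $P^{1}_\tau$ denotes the one-dimensional heat semigroup, then
\[
(P_\tau\p)''=\E\,P^1_\tau(\psi_\omega'').
\]
Mixtures of log-convex functions are log-convex, by H\"older's inequality. It therefore suffices to show that $\psi_\omega''$ is log-convex in $r^2$, and that $P^1_\tau$ preserves this property.

\medskip\noindent\underline{\textit{Step 1: the function $\psi_\omega''$.}}
Put $u=r^2+\omega$ and $\theta=\omega/u\in(0,1]$, and regard $w=\psi_\omega''$ as a function of $u$. Then $w=S+2(u-\omega)S_u$, where $S$ is evaluated at $\sqrt u$. Differentiating twice gives
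\[
\frac1S\begin{pmatrix}w&-2uw_u\\-2uw_u&4u^2w_{uu}\end{pmatrix}
=(1-\theta)\begin{pmatrix}c&b\\b&a+b\end{pmatrix}+\theta\begin{pmatrix}1&3d\\3d&15d-5b\end{pmatrix}.
\]
Both matrices on the right are non-negative definite by Lemma \ref{lem:pointwise}. Hence $w$ is positive, non-increasing and log-convex in $u$.

\medskip\noindent\underline{\textit{Step 2: the one-dimensional heat flow.}}
Now regard $w$ as an even function of $r$. We have
\begin{equation}\label{eq:cosh}
P^1_\tau w(r)=\sqrt{\frac2{\pi\tau}}\,e^{-r^2/2\tau}\int_0^\infty\cosh(rx/\tau)\,e^{-x^2/2\tau}w(x)\ud x .
\end{equation}
Fix $0<r_1<r_2<r_3$. On $(0,\infty)$ the function $P^1_\tau w$ is non-increasing, while $e^{r^2/2\tau}P^1_\tau w$ is strictly increasing. So there is a function $\alpha'e^{-\nu'r^2}$ with $0\leq\nu'<1/2\tau$ that agrees with $P^1_\tau w$ at $r_1$ and $r_3$. It equals $P^1_\tau g$ for some $g(x)=\alpha e^{-\nu x^2}$. We must show that $P^1_\tau w(r_2)\leq P^1_\tau g(r_2)$.

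Suppose not, and let $h=w-(1+\eta)g$ with $\eta>0$ small. Then $P^1_\tau h$ has the signs $-,+,-$ at $r_1,r_2,r_3$. By log-convexity, $\{x>0:h(x)\leq0\}$ is an interval, so the signs of $h$ form a subsequence of $+,-,+$. The kernel $\cosh(rx)=\sum_jr^{2j}x^{2j}/(2j)!$ is totally positive on $(0,\infty)^2$. Integration against such a kernel does not increase the number of sign changes, and it preserves the order of the signs when their number is unchanged \cite[Chapter 5]{Karlin}. In view of \eqref{eq:cosh}, this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:shape}
The class $\CC$ is preserved by $T^m_\tau$. For all $t>0$, $\lambda\geq0$, $\gamma\in\NN$ and $s\in[0,1]$, we have $\Phi(s,\cdot)\in\CC$.
\end{proposition}

\begin{proof}
We first note a closure property. Suppose that $\p_j\in\CC$ converge pointwise to a profile $\p$ that is continuous, smooth on $(0,\infty)$ and $o(r^2)$. Since $\p_j$ is convex and $\p_j'$ is concave, we get $\p_j'\to\p'$ and then $\p_j''\to\p''$ on $(0,\infty)$. The multiplicative form of the convexity inequality in \eqref{eq:class} passes to the limit, and it forces $\p''$ to be everywhere positive or identically zero. Thus $\p\in\CC$.

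Let $\p\in\CC$, $m>0$ and $h=\tau/j$. By dynamic programming, $(U_{mh}P_h)^j\p(x)$ is the supremum of
\[
\E\Big[\p\Big(x+W_\tau+m\int_0^\tau v\ud u\Big)-\frac m2\int_0^\tau|v|^2\ud u\Big]
\]
over adapted controls that are constant on each interval $[ih,(i+1)h)$. This expectation is continuous in $v$ for the $L^2$-norm, and such controls approximate every square integrable progressive control as $j\to\infty$. By \eqref{eq:control}, $(U_{mh}P_h)^j\p\to T^m_\tau\p$. Lemmas \ref{lem:hopflax} and \ref{lem:heat} and the closure property give $T^m_\tau\p\in\CC$.

Finally, $f_{t,0}$ is a multiple of $r^{p/(p-1)}$, which belongs to $\CC$, and $f_{t,\lambda}=U_{2\lambda}f_{t,0}$ for $\lambda>0$. The second assertion follows by induction over the steps of $\gamma$.
\end{proof}

\section{An upper bound for the ground state energy}\label{sec:upper}

In this section we show that $\GSE_p$ is an upper bound for the limit of $\GSE_{N,p}$. We use Guerra's interpolation \cite{Guerra} in the vector spin form of \cite{PanVec}, along a matrix path that activates the coordinates one after another. We will repeatedly use that $\|A\|_{\mathrm{op}}\to2$, almost surely and in $L^1$, and that
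\begin{equation}\label{eq:lip}
|H_N(\sigma)-H_N(\sigma')|\leq\tfrac N2\|A\|_{\mathrm{op}}\Norm{\sigma-\sigma'}_2\Norm{\sigma+\sigma'}_2 .
\end{equation}

\begin{lemma}\label{lem:guerra}
Let $D$ be non-negative definite with $\tr D=\kappa$. Fix $t,z,\epsilon>0$, $\lambda\geq0$ and $\gamma\in\NN$. There is a neighbourhood $\mathcal O$ of $D$ such that the set $\Sigma=\{\sigma:R(\sigma,\sigma)\in\mathcal O,\ \Norm{\sigma}_p^p\leq z\}$ satisfies
\[
\limsup_{N\to\infty}\frac1N\E\sup_{\Sigma}H_N\leq\Par_t(\lambda,\gamma)+tz+\epsilon .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $\gamma>0$, and by rotation invariance that $D=\diag(u_1,\ldots,u_\kappa)$ with $u_1\geq\cdots\geq u_\kappa$. For $s\in[0,u_1]$, let
\[
\pi(s)=\diag\big((s-u_1+u_k)_+\big)_{k\leq\kappa},\qquad\theta(s)=\frac{\tr\pi(s)}\kappa,\qquad\tilde\gamma(s)=\theta'(s)\gamma(\theta(s)).
\]
The derivative $\pi'(s)$ is the projection on the first $k(s)$ coordinates, where $k(s)$ is non-decreasing, and $\theta'=k/\kappa$. So $\tilde\gamma$ is a non-decreasing step function. Denote its distinct values by $m_0<\cdots<m_{r-1}$, with $m_j$ taken on $[s_j,s_{j+1})$. Since $\tr(\pi\pi')=\kappa\theta$,
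\begin{equation}\label{eq:corr}
\frac14\sum_jm_j\big(|\pi(s_{j+1})|^2-|\pi(s_j)|^2\big)=\frac12\int_0^{u_1}\tilde\gamma\tr(\pi\pi')\ud s=\frac\kappa2\int_0^1s\gamma(s)\ud s .
\end{equation}
Let $Y$ be the centred Gaussian process with independent increments and covariance $\pi(s)$. Define $\Psi_r=f_{t,\lambda}$ and
\[
\Psi_j(y)=\frac1{m_j}\log\E\exp m_j\Psi_{j+1}(y+Y_{s_{j+1}}-Y_{s_j}).
\]

\noindent\underline{\textit{Step 1: $\Psi_0(0)\leq\Phi(0,0)$.}}
Consider a time interval on which $k$ and $\tilde\gamma$ are constant. There $Y$ is a Brownian motion in $\R^k\subset\R^\kappa$. At points of $\R^k$, the Laplacian of $\Phi$ in the first $k$ variables is $C+(k-1)S$, and $\nabla\Phi\in\R^k$. By \eqref{eq:PDE}, the drift of $\exp(\tilde\gamma\Phi(\theta(s),Y_s))$ is a positive multiple of
\[
C+(k-1)S-\frac k\kappa\big(C+(\kappa-1)S\big)=\Big(1-\frac k\kappa\Big)(C-S).
\]
This is non-positive by Proposition \ref{prop:shape} and \eqref{eq:CS}, so the process is a supermartingale. Backward induction over these intervals proves the claim.

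\medskip\noindent\underline{\textit{Step 2: interpolation.}}
Take $\beta>m_{r-1}$ and $\eta\in(0,1)$. Let $\mathcal X\subset\Sigma$ be an $\eta$-net for $\Norm{\cdot}_2$ with at most $(L/\eta)^{\kappa N}$ points. Let $(w_\alpha)_{\alpha\in\mathbb N^r}$ be a Ruelle cascade with parameters $m_j/\beta$. Write $\pi_{\alpha\alpha'}=\pi(s_{\alpha\wedge\alpha'})$, where $\alpha\wedge\alpha'$ is the length of the common initial segment. Take independent centred Gaussian fields $Z_{\alpha,i}\in\R^\kappa$, $i\leq N$, with covariance $\pi_{\alpha\alpha'}$, and $V_\alpha\in\R$ with covariance $\frac12|\pi_{\alpha\alpha'}|^2$. Define
\[
\phi(v)=\frac1{\beta N}\E\log\sum_\alpha w_\alpha\sum_{\sigma\in\mathcal X}\exp\beta\Big(\sqrt v\big(H_N(\sigma)+\sqrt NV_\alpha\big)+\sqrt{1-v}\sum_iZ_{\alpha,i}\cdot\sigma_i\Big).
\]
The covariance of $H_N$ is $\frac N2|R|^2$, so Gaussian integration by parts gives
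\[
\phi'(v)=\frac\beta4\E\big\langle|R(\sigma^1,\sigma^1)-D|^2-|R(\sigma^1,\sigma^2)-\pi_{\alpha^1\alpha^2}|^2\big\rangle\leq\frac\beta4\sup_{R\in\mathcal O}|R-D|^2 .
\]
Cascade averages are computed by the recursion defining $\Psi$ \cite[Theorem 2.9]{PanBook}. Hence $\phi(1)$ is at least $N^{-1}\E\max_{\mathcal X}H_N$ plus the quantity \eqref{eq:corr}. The inequality $Z\cdot\sigma_i\leq f_{t,\lambda}(Z)-\lambda|\sigma_i|^2+t|\sigma_i|^p$ similarly gives
\[
\phi(0)\leq\frac\kappa\beta\log\frac L\eta+\Psi_0(0)-\lambda\inf_{R\in\mathcal O}\tr R+tz .
\]
By \eqref{eq:lip}, replacing $\mathcal X$ by $\Sigma$ costs at most $L\eta$. We conclude by choosing first $\eta$ small, then $\beta$ large, and finally $\mathcal O$ small.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\limsup_{N\to\infty}\E\,\GSE_{N,p}\leq\GSE_p$.
\end{proposition}

\begin{proof}
Fix $\rho,\epsilon>0$. Configurations in $S_p^N$ satisfy $\tr R(\sigma,\sigma)\leq1$, and those with trace at most $\epsilon$ have energy at most $N\epsilon\|A\|_{\mathrm{op}}/2$. Let $D$ be non-negative definite with $\tr D=\kappa T\in[\epsilon,1]$. Apply Lemma \ref{lem:guerra} to $\sigma/\sqrt T$, with $t=(\rho^2T)^{p/2-1}$, $z=T^{-p/2}$ and nearly optimal $(\lambda,\gamma)$. On the configurations of $S^N_p$ with self-overlap near $D$, the expected maximum of $\rho^2H_N/N-\rho^p$ is then asymptotically at most
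\[
\rho^2T\big(\K(t)+tz+2\epsilon\big)-\rho^p\leq t^{\frac2{p-2}}\K(t)+2\rho^2\epsilon\leq\Lambda+2\rho^2\epsilon .
\]
Finitely many such neighbourhoods cover all the self-overlaps. By Gaussian concentration, $g=\limsup_N\E\,\GSE_{N,p}$ satisfies $g\rho^2-\rho^p\leq\Lambda$ for every $\rho>0$. Optimizing over $\rho$ gives $g\leq\GSE_p$.
\end{proof}

\section{Convexity on the steps of the order parameter}\label{sec:convex}

This section contains the key estimate. It applies to every step of every $\gamma\in\NN$, by Proposition \ref{prop:shape} and Lemma \ref{lem:density}. We state it slightly more generally so that it also applies to limits.

\begin{proposition}\label{prop:convex}
Let $m\geq0$ and $s_1<s_2$. Suppose that $\Phi(s,\cdot)=T^m_{s_2-s}\p$ is a non-constant element of $\CC$ for $s\in(s_1,s_2)$, where $\p$ is convex, radial and $o(|x|^2)$. Let $F>0$ be a radially non-increasing solution of $\partial_sF=\frac12\Delta F$ on $(s_1,s_2)$ with Gaussian decay. Then
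\[
\frac{\mathrm d^3}{\mathrm ds^3}\int|\nabla\Phi|^2e^{m\Phi}F\ud x>0\qquad\text{on }(s_1,s_2).
\]
\end{proposition}

\begin{proof}
Write $\langle\psi\rangle=\int\psi e^{m\Phi}F\ud x$ and $\mathcal L=\partial_s+\frac12\Delta+m\nabla\Phi\cdot\nabla$. For $\psi$ with derivatives of polynomial growth, $\frac{\mathrm d}{\mathrm ds}\langle\psi\rangle=\langle\mathcal L\psi\rangle$. Summing over repeated indices, \eqref{eq:PDE} gives
\[
\mathcal L\Phi_i=0,\qquad\mathcal L\Phi_{ij}=-m\Phi_{il}\Phi_{jl},\qquad\mathcal L\Phi_{ijk}=-m(\Phi_{ijl}\Phi_{kl}+\Phi_{ikl}\Phi_{jl}+\Phi_{jkl}\Phi_{il}).
\]
As in the scalar case \cite{ACprop,Lop1}, it follows that
\begin{equation}\label{eq:ito}
\begin{gathered}
\frac{\mathrm d}{\mathrm ds}\langle|\nabla\Phi|^2\rangle=\langle|\nabla^2\Phi|^2\rangle,\qquad\frac{\mathrm d}{\mathrm ds}\langle\Delta\Phi\rangle=-m\langle|\nabla^2\Phi|^2\rangle,\\
\frac{\mathrm d}{\mathrm ds}\langle|\nabla^2\Phi|^2\rangle=\big\langle|\nabla^3\Phi|^2-2m\tr(\nabla^2\Phi)^3\big\rangle .
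\end{gathered}
\end{equation}
One more differentiation shows that the third derivative in the statement is $\langle\mathcal I\rangle$, where
\[
\mathcal I=|\nabla^4\Phi|^2-12m\,\Phi_{ij}\Phi_{ikl}\Phi_{jkl}+6m^2\tr(\nabla^2\Phi)^4 .
\]
Let $n=\kappa-1$, and evaluate at $x=re_1$. For distinct $i,j\geq2$, the non-zero derivatives of orders two to four are, up to permutation of the indices,
\begin{gather*}
\Phi_{11}=C,\quad\Phi_{ii}=S,\quad\Phi_{111}=C',\quad\Phi_{1ii}=S',\\
\Phi_{1111}=C'',\quad\Phi_{11ii}=S'',\quad\Phi_{iiii}=3S'/r,\quad\Phi_{iijj}=S'/r .
\end{gather*}
Therefore
\begin{align*}
\mathcal I&=(C'')^2-12mC(C')^2+6m^2C^4\\
&\quad+n\Big(6(S'')^2+3(n+2)\frac{(S')^2}{r^2}-12m(C+2S)(S')^2+6m^2S^4\Big).
\end{align*}
We remove the term $-12mC(C')^2$ by an integration by parts. The function $h=-6mC^2C'$ is non-negative and $F$ is non-increasing in $r$, so
\[
\int_0^\infty\Big(h'+\Big(\frac nr+mrS\Big)h\Big)r^ne^{m\Phi}F\ud r=-\int_0^\infty h\,r^ne^{m\Phi}\,\partial_rF\ud r\geq0 .
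\]
Thus $\langle\mathcal I\rangle\geq\langle\mathcal I-h'-(n/r+mrS)h\rangle$. In terms of \eqref{eq:abcd} and $y=mr^2S\geq0$, the last integrand equals $S^2r^{-4}Q_n$, where
\begin{equation}\label{eq:Q}
\begin{aligned}
Q_n&=a^2+6yc^2a+6y^2c^4-6y(n+y)c^2b\\
&\quad+n\big(6(2d-b)^2+3(n+2)d^2-12y(2+c)d^2+6y^2\big).
\end{aligned}
\end{equation}
Lemma \ref{lem:poly} shows that, for $n\geq2$, the constraints \eqref{eq:constraints} imply $Q_n\geq0$, with strict inequality when $d>0$. Since $S$ is positive and tends to zero, $d>0$ on some open set. This proves the proposition.
\end{proof}

\section{The optimal order parameter}\label{sec:opt}

In this section we prove parts (ii) and (iii) of Theorem \ref{thm:frsb}. We start with the first order conditions, which are discrete analogues of those in \cite{JT}.

\begin{lemma}\label{lem:KKT}
For every $\delta$, there is a maximizer $t$ of $t^{2/(p-2)}\K_\delta(t)$, and a minimizer $(\lambda,\gamma)$ of $\Par_t$ over $[0,\infty)\times\NN_\delta$. For all such optimizers, $t$, $1/t$, $\lambda$ and $\int\gamma$ are bounded uniformly in $\delta$. Writing $\gamma=\sum_j\mu_j\mathbf 1_{[j\delta,1)}$, we have
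\begin{gather}
\Theta(j\delta)\geq0,\quad\mu_j\Theta(j\delta)=0,\qquad\Gamma(1)\geq1,\quad\lambda(\Gamma(1)-1)=0,\label{eq:KKT}\\
\E\,M_1\cdot W_1=\frac p2t\,\E|M_1|^p>0,\qquad\frac{\E\,M_1\cdot W_1}{(\E|M_1|^p)^{2/p}}=\GSE_p^\delta .\label{eq:value}
\end{gather}
\end{lemma}

\begin{proof}
Taking $Z=2W_1$ in \eqref{eq:mart}, and using $\int\gamma\leq2\int s\gamma$, gives
\begin{equation}\label{eq:coercive}
\Par_t(\lambda,\gamma)\geq3\kappa\lambda+\frac{3\kappa}4\int_0^1\gamma\ud s-t\,\E|2W_1|^p .
\end{equation}
So the infimum defining $\K_\delta(t)$ is attained, and \eqref{eq:KKT} follows from \eqref{eq:grad}. The function $\K_\delta$ is convex by Lemma \ref{lem:mart}, and hence continuous. We have $\K_\delta(t)\leq\Par_t(0,0)=Lt^{-1/(p-1)}$, so $\limsup_{t\to0}t^{2/(p-2)}\K_\delta(t)\leq0$. As $t\to\infty$, we have $f_{t,1}(x)\leq\frac12|x|^2+o(1)$, so $\K_\delta(t)\leq\Par_t(1,0)\leq-\kappa/2+o(1)$. These bounds are uniform in $\delta$, and $\Lambda_\delta\geq\Lambda>0$. Maximizers $t$ therefore exist and lie in a fixed compact subset of $(0,\infty)$. The bounds on $\lambda$ and $\int\gamma$ follow from \eqref{eq:coercive}.

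By \eqref{eq:KKT}, $\int\gamma(s)(\Gamma(s)-s)\ud s=\sum_j\mu_j\Theta(j\delta)=0$. Hence \eqref{eq:mart} reduces to
\[
\K_\delta(t)=\E\,M_1\cdot W_1-t\,\E|M_1|^p .
\]
The convex function $\K_\delta$ lies below the two differentiable functions $u\mapsto\Lambda_\delta u^{-2/(p-2)}$ and $u\mapsto\Par_u(\lambda,\gamma)$, and it touches both at $u=t$. Their derivatives at $t$ must agree, which gives $\K_\delta(t)=(\frac p2-1)t\,\E|M_1|^p$. Since $\K_\delta(t)>0$, this proves the first part of \eqref{eq:value}. The second follows by substituting $\Lambda_\delta=(\frac p2-1)t^{p/(p-2)}\E|M_1|^p$ into \eqref{eq:GSE}.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:frsb}(ii)).]
Fix optimizers as in Lemma \ref{lem:KKT}, and let $\mathcal A=\{j\delta:\mu_j>0\}\cup\{1\}$. Then $\Theta=0$ on $\mathcal A$, and $\Theta\geq0$ at every multiple of $\delta$. Moreover $\Theta'(s)=s-\Gamma(s)$, so $\Theta(s)-s^2/2$ is concave. Thus, whenever $s,s+h\in[0,1]$,
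\begin{equation}\label{eq:semi}
\Theta(s+h)\leq\Theta(s)+h\Theta'(s)+h^2/2 .
\end{equation}

\noindent\underline{\textit{Step 1: $|\Theta'|\leq\delta/2$ on $\mathcal A$.}}
We have $\Theta'(0)=0$. At points of $\mathcal A\cap(0,1)$, the bound follows from \eqref{eq:semi} with $h=\pm\delta$. If $\lambda>0$, then $\Theta'(1)=0$ by \eqref{eq:KKT}.

Suppose that $\lambda=0$. The maximizer in \eqref{eq:f} then satisfies $X_1=tp|M_1|^{p-2}M_1$. Take the inner product with $M_1$ and use \eqref{eq:X} and \eqref{eq:value} to get
\[
\E\,M_1\cdot W_1=\kappa\int_0^1\gamma\,\Gamma\ud s=\kappa\int_0^1s\gamma\ud s .
\]
In particular, $\gamma\not\equiv0$. On the other hand, \eqref{eq:ito} and $\Delta\Phi\geq0$ give $\E\Delta\Phi(s,X_s)\geq\kappa\int_s^1\gamma\,\Gamma'\ud u$. Consequently,
\[
\E\,M_1\cdot W_1=\int_0^1\E\Delta\Phi(s,X_s)\ud s\geq\kappa\int_0^1s\gamma\,\Gamma'\ud s .
\]
Comparing the last two displays and integrating by parts, we find
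\[
0\leq\int_0^1s\gamma\,\Theta''\ud s=\sum_j\mu_j\big(\Theta'(1)-j\delta\,\Theta'(j\delta)\big).
\]
Hence $\Theta'(1)\geq-\delta/2$. Since $\Theta'(1)\leq0$ by \eqref{eq:KKT}, the claim holds at $1$ as well.

\medskip\noindent\underline{\textit{Step 2: $-\delta^2/8\leq\Theta\leq\delta/2$ on $[0,1]$.}}
The lower bound follows from the concavity of $\Theta(s)-s^2/2$ between consecutive multiples of $\delta$. Let $s_1<s_2$ be consecutive points of $\mathcal A$. By Proposition \ref{prop:convex}, $\Theta''''=-\Gamma'''<0$ on $(s_1,s_2)$. The remainder formula for Hermite interpolation shows that $\Theta$ lies below the cubic with the same values and slopes at the endpoints. By Step 1,
\[
\Theta(s)\leq\frac{(s-s_1)(s_2-s)}{(s_2-s_1)^2}\big((s_2-s)\Theta'(s_1)-(s-s_1)\Theta'(s_2)\big)\leq\frac\delta8 .
\]
To the left of $\min\mathcal A$ we have $\gamma=0$, so $\Gamma$ is convex there by \eqref{eq:ito}. On that interval $\Theta'$ is concave and at least $-\delta/2$ at both ends, and it follows that $\Theta\leq\delta/2$.

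\medskip\noindent\underline{\textit{Step 3: conclusion.}}
Step 2 and \eqref{eq:semi} with $h=\pm\sqrt\delta$ give $\Theta'(s)\geq-\frac98\sqrt\delta$ for $s\leq1-\sqrt\delta$, and $\Theta'(s)\leq\frac98\sqrt\delta$ for $s\geq\sqrt\delta$. For $s>1-\sqrt\delta$, concavity gives $\Theta'(s)\geq\Theta'(1)-\sqrt\delta$. For $s<\sqrt\delta$, we have $\Theta'(s)\leq s$. In all cases $|\Theta'(s)|\leq2\sqrt\delta$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:frsb}(iii)).]
Suppose that $\gamma_\delta(s_2)-\gamma_\delta(s_1)\to0$ along a sequence $\delta\to0$, and let $\Phi_\delta$ and $F_\delta$ be the associated functions. By Lemma \ref{lem:KKT}, the numbers $\gamma_\delta(s_2)$ are bounded and \eqref{eq:growth} holds uniformly in $\delta$. Pass to a subsequence along which $\gamma_\delta(s_1)\to m$, the convex functions $\Phi_\delta(s_2,\cdot)$ converge to some $\p$, and the radially monotone functions $F_\delta(s_1,\cdot)$ converge almost everywhere to some $F_1$.

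Fix $s\in(s_1,s_2)$. The operator $T^m_\tau$ is monotone in $m$, so $\Phi_\delta(s,\cdot)$ lies between the images of $\Phi_\delta(s_2,\cdot)$ under $T^{\gamma_\delta(s_1)}_{s_2-s}$ and $T^{\gamma_\delta(s_2)}_{s_2-s}$. It therefore converges to $\Phi(s,\cdot)=T^m_{s_2-s}\p$, and the gradients converge by convexity. The closure property in the proof of Proposition \ref{prop:shape} gives $\Phi(s,\cdot)\in\CC$. By Lemma \ref{lem:density},
\[
F_\delta(s,x)=\E\Big[F_\delta(s_1,x+W_{s-s_1})\exp\Big(-\int_{(s_1,s]}\Phi_\delta(u,x+W_{s-u})\ud\gamma_\delta(u)\Big)\Big],
\]
and this converges to $F(s,x)=P_{s-s_1}F_1(x)$. Each $F_\delta(s,\cdot)$ is bounded by the density of $W_s$. Dominated convergence and part (ii) now yield
\[
\int|\nabla\Phi|^2e^{m\Phi}F\ud x=\lim_{\delta\to0}\kappa\,\Gamma_\delta(s)=\kappa s\qquad\text{for all }s\in(s_1,s_2).
\]
In particular, $\Phi(s,\cdot)$ is not constant and $F>0$. This contradicts Proposition \ref{prop:convex}.
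\end{proof}

\section{The algorithm}\label{sec:alg}

In this section we turn a martingale with almost linear variance into a spin configuration. The scheme is the incremental message passing of \cite{Montanari,AMS}. We implement it with orthogonal queries whose answers are exactly Gaussian. This device rests on the conditioning argument of \cite{Bolthausen} and is taken from \cite{Reeves,Herman}.

\begin{lemma}\label{lem:query}
Let $q_1,q_2,\ldots$ be orthonormal vectors in $\R^N$, and let $\Pi_i$ be the projection on the orthogonal complement of $q_1,\ldots,q_i$. Define
\[
w_i=\sqrt N\,\Pi_iAq_i+\sum_{l\leq i}\eta_{il}q_l,
\]
where the $\eta_{il}$ are fresh standard Gaussians. Suppose that each $q_i$ is a function of $w_1,\ldots,w_{i-1}$ and of auxiliary randomness independent of $A$ and $\eta$. Then the $w_i$ are independent standard Gaussian vectors, independent of the auxiliary randomness. Moreover, $q_i\cdot Aq_i$ is centred Gaussian with variance $2/N$, and $q_l\cdot Aq_i=N^{-1/2}q_l\cdot w_i$ for $l>i$.
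\end{lemma}

\begin{proof}
Condition on the auxiliary randomness and on $Aq_l$ and $w_l$ for $l<i$. By induction and orthogonal invariance, $\Pi_{i-1}A\Pi_{i-1}$ has the conditional law of $\Pi_{i-1}A'\Pi_{i-1}$, where $A'$ is an independent copy of $A$. So $\sqrt N\,\Pi_iAq_i$ is conditionally a standard Gaussian vector in the range of $\Pi_i$, and $q_i\cdot Aq_i$ has the stated law. The sum in $w_i$ supplies the missing directions. The last identity is immediate from the definition.
\end{proof}

Let $J\geq2$ be an integer and $h=1/J$. Take $\delta\leq h^4/64$, and let $M$ be the martingale associated with the optimizers in Lemma \ref{lem:KKT}. By Theorem \ref{thm:frsb}(ii), every increment $\Gamma(jh)-\Gamma((j-1)h)$ is within $h^2/2$ of $h$.

We approximate $M_1$ in $L^p$ by a polynomial $Z$ in the increments of $W$ over a finite refinement of the grid $(jh)_{j\leq J}$. As a functional of $W$, the variable $M_1$ commutes with rotations. After averaging, we may assume that $Z$ commutes with signed permutations of the coordinates. The increments inside the $j$'th interval are linear functions of $\xi_j=(W_{jh}-W_{(j-1)h})/\sqrt h$ and of an independent standard Gaussian vector $\xi_j'$. Hence $Y_j=Z_{jh}-Z_{(j-1)h}$ is a polynomial in $(\xi_l,\xi_l')_{l\leq j}$. By symmetry and the martingale property, a good enough approximation satisfies
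\begin{equation}\label{eq:Y}
Z=\sum_{j=1}^JY_j,\qquad\E\,Y_jY_l^T=v_j\mathbf 1_{j=l}I,\qquad|v_j-h|\leq h^2 .
\end{equation}

The algorithm keeps a copy of the variables $(\xi_j,\xi_j')$ at each of the $N$ sites. It samples $\xi_1$ and all the $\xi_j'$ independently. For $j=1,\ldots,J$, it then proceeds as follows.
\begin{enumerate}
\item Evaluate $Y_j$ at every site. This gives vectors $\mathbf Y_j(1),\ldots,\mathbf Y_j(\kappa)\in\R^N$.
\item Continue the Gram-Schmidt process with these vectors to obtain new queries $q_{j,1},\ldots,q_{j,\kappa}$. If a residual vanishes, use any unit vector orthogonal to the previous queries.
\item Compute the answers $w_{j,k}$ of Lemma \ref{lem:query}, and use the $i$'th entry of $w_{j,k}$ as the $k$'th coordinate of $\xi_{j+1}$ at site $i$.
\end{enumerate}
The output is $\sigma$ with $\sigma(k)=\sum_j\mathbf Y_j(k)$. There are $\kappa J$ multiplications by $A$, and everything else takes $O(N)$ operations.

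\begin{proposition}\label{prop:alg}
As $N\to\infty$, in probability, $\Norm{\sigma}_p^p\to\E|Z|^p$ and $H_N(\sigma)/N$ converges to a number within $3\kappa h$ of $\E\,Z\cdot W_1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:query}, the variables at different sites are independent copies of $(\xi_j,\xi_j')_j$. The law of large numbers gives the first claim. Together with \eqref{eq:Y}, it shows that the Gram matrix of the vectors $\mathbf Y_j(k)/\sqrt N$ converges to the diagonal matrix with entries $v_j$. Therefore $|\mathbf Y_j(k)/\sqrt N-\sqrt{v_j}\,q_{j,k}|\to0$. For $l>j$, Lemma \ref{lem:query} then gives
\[
\frac1N\mathbf Y_l(k)\cdot A\mathbf Y_j(k)=\frac{\sqrt{v_j}}N\,\mathbf Y_l(k)\cdot w_{j,k}+o(1)\longrightarrow\sqrt{v_j}\;\E\,Y_l(k)\xi_{j+1}(k).
\]
This limit vanishes unless $l=j+1$, by the martingale property. The terms with $l=j$ also tend to zero. Hence
\begin{equation}\label{eq:energy}
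\frac{H_N(\sigma)}N\longrightarrow\sum_{j=1}^{J-1}\sqrt{v_j}\;\E\,Y_{j+1}\cdot\xi_{j+1},\qquad\text{while}\qquad\E\,Z\cdot W_1=\sum_{j=1}^J\sqrt h\;\E\,Y_j\cdot\xi_j .
\end{equation}
The claim follows from $|\E\,Y_j\cdot\xi_j|\leq\kappa\sqrt{2h}$ and $|\sqrt{v_j}-\sqrt h|\leq h^{3/2}$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

We first combine the preceding sections for $2<p<\infty$, and then list the changes needed for $p=\infty$.

\begin{proof}[Proof (Theorems \ref{thm:alg} and \ref{thm:frsb}(i), $p<\infty$).]
Run the algorithm and return $\sigma/\Norm{\sigma}_p\in S_p^N$. We have $(\E|M_1|^p)^{2/p}\geq\kappa\,\Gamma(1)\geq\kappa$. By Proposition \ref{prop:alg} and \eqref{eq:value}, if $Z$ is close enough to $M_1$, then the energy per site of the output is at least $\GSE_p^\delta-4h$ with probability tending to one. Gaussian concentration of $\GSE_{N,p}$ and Proposition \ref{prop:upper} give, almost surely,
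\[
\GSE_p-4h\leq\GSE^\delta_p-4h\leq\liminf_{N\to\infty}\GSE_{N,p}\leq\limsup_{N\to\infty}\GSE_{N,p}\leq\GSE_p .
\]
This holds whenever $\delta\leq h^4/64$, which proves Theorem \ref{thm:frsb}(i). Since $\GSE_p>0$, the output is an $\epsilon$-maximizer with probability tending to one once $h$ is small enough.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:overlap}, $p<\infty$).]
Choose $1\leq j_0<J$ with $|j_0h-q|\leq h$, and run the first $j_0$ rounds of the algorithm. Discard the answers of round $j_0$. Continue in $r$ branches, each with its own independently sampled $\xi_{j_0+1}$ and $(\xi_j')_{j>j_0}$. Orthogonalize every new query against all earlier queries in all branches.

Lemma \ref{lem:query} still applies, and the increments $Y_j$ with $j>j_0$ in different branches are uncorrelated. So the proof of Proposition \ref{prop:alg} applies to each output $\sigma^l$. The only change is that the term $j=j_0$ is missing from the limit in \eqref{eq:energy}, and this term is at most $2\kappa h$. By the law of large numbers, for $l\neq l'$,
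\[
R(\sigma^l,\sigma^{l'})\to\sum_{j\leq j_0}v_j\,I,\qquad\Norm{\sigma^l}_2^2\to\kappa\sum_{j\leq J}v_j .
\]
By \eqref{eq:Y}, the two sums are within $2h$ of $q$ and of $1$ respectively. Normalizing the outputs and taking $h$ small proves the theorem.
\end{proof}

\begin{proof}[Proof (the case $p=\infty$).]
Rescale the spins to have norm $\sqrt\kappa$, which multiplies $H_N$ by $\kappa$. The terminal condition $\sqrt\kappa|x|=\sup_{|z|=\sqrt\kappa}z\cdot x$ belongs to $\CC$, so Sections \ref{sec:shape} and \ref{sec:convex} apply unchanged. Lemmas \ref{lem:mart} and \ref{lem:guerra} hold with the same proofs, after deleting the terms containing $t$ or $\lambda$ and imposing $|Z|=|\sigma_i|=\sqrt\kappa$. All self-overlaps now have trace $\kappa$, and a finite cover of them gives $\limsup_N\E\,\GSE_{N,\infty}\leq\GSE_\infty$.

The choice $Z=\sqrt\kappa\,W_{1/3}/|W_{1/3}|$ in \eqref{eq:mart} and the monotonicity of $\gamma$ give
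\[
\Par(\gamma)\geq\kappa\,\E|W_{1/3}|/\sqrt\kappa+\frac{3\kappa}8\int_{1/3}^1(1-s)\gamma(s)\ud s .
\]
This replaces \eqref{eq:coercive}. It shows that $\GSE_\infty>0$, that minimizers $\gamma_\delta$ exist, and that $\gamma_\delta(s)$ is bounded uniformly in $\delta$ for each $s<1$. The conditions \eqref{eq:KKT} hold, with $\Gamma(1)=1$ automatically, and $\kappa\,\GSE^\delta_\infty=\E\,M_1\cdot W_1$. The proof of Theorem \ref{thm:frsb}(ii) goes through with $\Theta'(1)=0$. In the proof of part (iii), subtract the constant $\Phi_\delta(s_2,0)$ from $\Phi_\delta$. The result lies between $0$ and $L(1+|x|)$ for $s\leq s_2$, and this replaces \eqref{eq:growth}.

Finally, in the algorithm approximate $M_1$ by $Z$ in $L^2$, and rescale each spin of the output to have norm $\sqrt\kappa$. Since $|M_1|=\sqrt\kappa$, this moves the output by at most $(\E|Z-M_1|^2)^{1/2}+o(1)$ in the norm $\Norm{\cdot}_2$. The change in the overlaps is therefore arbitrarily small, and by \eqref{eq:lip} so is the change in the energy per site. The two preceding proofs now apply.
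\end{proof}

\appendix
\section{A polynomial inequality}\label{app}

In this appendix we prove the inequality used in Proposition \ref{prop:convex}. It is the only place where $\kappa\geq3$, rather than $\kappa\geq2$, is needed.

\begin{lemma}\label{lem:poly}
Let $n\geq2$ be an integer and $y\geq0$. If $a,b,c$ and $d=1-c$ satisfy \eqref{eq:constraints}, then the quantity $Q_n$ in \eqref{eq:Q} is non-negative, and it is positive when $d>0$.
\end{lemma}

\begin{proof}
If $d=0$, then $b=0$ and $a\geq0$, so every term of $Q_n$ is non-negative. Assume that $d>0$, and write
\[
b=(2+x)d,\qquad y=vd,\qquad v=\tfrac32+\nu .
\]
The constraints give $v\geq0$ and $-2\leq x\leq1-\frac95d$.

\medskip\noindent\underline{\textit{Step 1: the case $n=2$.}}
Use $a^2\geq2a_0a-a_0^2$ with $a_0=c(8d^2-2cy)$, and then $ca\geq b^2-cb$. This gives
\[
a^2+6yc^2a\geq(16d^2+2cy)(b^2-cb)-c^2(8d^2-2cy)^2 .
\]
Substituting into \eqref{eq:Q}, we obtain
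\begin{align*}
\frac{Q_2}{d^2}&\geq12x^2+24+(16d^2+2cdv)(2+x)^2-(16cd+14c^2v)(2+x)\\
&\quad-4c^2(4d-cv)^2-24d(2+c)v+\big(12+6c^4-6c^2d(2+x)\big)v^2\\
&=B+2cdvx^2+6c^2d(1-x)\nu^2\geq B,
\end{align*}
where $B=\alpha_1x^2+\alpha_2x\nu+\alpha_3\nu^2+\beta_1x+\beta_2\nu+\beta_0$ has coefficients
\begin{align*}
\alpha_1&=12+16d^2,&\beta_1&=-21+\tfrac{49}2d+74d^2-\tfrac{27}2d^3,\\
\alpha_2&=-2(7-9d)(1-d^2),&\beta_2&=14-36d+36d^3-26d^4,\\
\alpha_3&=12+2c^4-18c^2d,&\beta_0&=\tfrac{27}2-41d-49d^2+227d^3-\tfrac{215}2d^4 .
\end{align*}
On $[0,1]$ we have $\alpha_1\geq12$, $\alpha_3\geq9$ and $|\alpha_2|\leq14$, so $4\alpha_1\alpha_3-\alpha_2^2>0$. The minimum of $B$ over $(x,\nu)\in\R^2$ therefore has the sign of
\[
\mathcal D=(4\alpha_1\alpha_3-\alpha_2^2)\beta_0-\alpha_3\beta_1^2-\alpha_1\beta_2^2+\alpha_2\beta_1\beta_2 .
\]
Expanding gives
\begin{align*}
2\mathcal D&=4032-24540d+66613d^2-54875d^3-253058d^4+1305483d^5\\
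&\quad-2691252d^6+2927187d^7-1611894d^8+334377d^9+7143d^{10}.
\end{align*}
Since $c+d=1$, this can be rewritten as
\begin{align*}
2\mathcal D&=4032c^{10}+15780c^9d+27193c^8d^2+78429c^7d^3+13341c^6d^4+289112c^5d^5\\
&\quad+537258c^4d^6+388032c^3d^7+291904c^2d^8+104448cd^9+9216d^{10}.
\end{align*}
Every coefficient is positive, so $Q_2>0$.

\medskip\noindent\underline{\textit{Step 2: the case $n\geq3$.}}
From \eqref{eq:Q},
\[
\frac{Q_n-Q_2}{6(n-2)d^2}=x^2+2+\frac n2-\big(2d(2+c)+c^2(2+x)\big)v+v^2\geq x^2+\frac72-\Big(2-c+\frac{c^2}2\Big)^2,
\]
where we used $x\leq1$ and minimized over $v$. If $c\geq\frac16$, the last square is less than $\frac72$. If $c<\frac16$, it is at most $4-3c$. In that case $x\leq-\frac45+\frac95c<0$, so $x^2\geq\frac12-3c$. In both cases $Q_n\geq Q_2>0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACprop} A.~Auffinger and W.-K.~Chen, On properties of Parisi measures, \emph{Probab. Theory Related Fields} 161 (2015).

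\bibitem{ACunique} A.~Auffinger and W.-K.~Chen, The Parisi formula has a unique minimizer, \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{Bolthausen} E.~Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington-Kirkpatrick model, \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{BD} M.~Bou\'e and P.~Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} 26 (1998).

\bibitem{HBChen} H.-B.~Chen, FRSB in the SK spin glass: convergence to full-interval support at zero temperature, arXiv:2607.18032.

\bibitem{ChenSen} W.-K.~Chen and A.~Sen, On $\ell_p$-Gaussian-Grothendieck problem, arXiv:2012.09343.

\bibitem{Dominguez} T.~Dominguez, The $\ell^p$-Gaussian-Grothendieck problem with vector spins, \emph{Electron. J. Probab.} 27 (2022).

\bibitem{AMS} A.~El Alaoui, A.~Montanari and M.~Sellke, Optimization of mean-field spin glasses, \emph{Ann. Probab.} 49 (2021).

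\bibitem{Guerra} F.~Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{GRSW} V.~Guruswami, P.~Raghavendra, R.~Saket and Y.~Wu, Bypassing UGC from some optimal geometric inapproximability results, \emph{ACM Trans. Algorithms} 12 (2016).

\bibitem{Herman} D.~Herman, S.~Chakrabarti, J.~L.~Kim and G.~Ozgul, A fully polynomial approximation algorithm for the Sherrington-Kirkpatrick model, arXiv:2611.05446.

\bibitem{JT} A.~Jagannath and I.~Tobasco, Some properties of the phase diagram for mixed $p$-spin glasses, \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem{Karlin} S.~Karlin, \emph{Total Positivity}, Vol.~I, Stanford University Press, 1968.

\bibitem{KNS} G.~Kindler, A.~Naor and G.~Schechtman, The UGC hardness threshold of the $L_p$ Grothendieck problem, \emph{Math. Oper. Res.} 35 (2010).

\bibitem{Lop1} P.~Lopatto, Full replica symmetry breaking in the Sherrington-Kirkpatrick model, arXiv:2607.11756.

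\bibitem{Lop2} P.~Lopatto, Parisi measure of the Sherrington-Kirkpatrick model with external field, arXiv:2610.00127.

\bibitem{MMMO} S.~Mei, T.~Misiakiewicz, A.~Montanari and R.~I.~Oliveira, Solving SDPs for synchronization and MaxCut problems via the Grothendieck inequality, arXiv:1703.08729.

\bibitem{Montanari} A.~Montanari, Optimization of the Sherrington-Kirkpatrick Hamiltonian, \emph{Proc. FOCS} (2019).

\bibitem{Mourrat} J.-C.~Mourrat, Un-inverting the Parisi formula, preprint (2023).

\bibitem{OpenAI} OpenAI, Full support of the zero-temperature Sherrington-Kirkpatrick order parameter, preprint (2026), github.com/openai/math.

\bibitem{PanBook} D.~Panchenko, \emph{The Sherrington-Kirkpatrick Model}, Springer, 2013.

\bibitem{PanVec} D.~Panchenko, Free energy in the mixed $p$-spin models with vector spins, \emph{Ann. Probab.} 46 (2018).

\bibitem{Pei} Y.~R.~Pei, Upper deviations of the Sherrington-Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures, arXiv:2610.06480.

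\bibitem{Reeves} G.~Reeves, Dimension-free bounds for generalized first-order methods via Gaussian coupling, arXiv:2508.10782.

\bibitem{Subag} E.~Subag, Following the ground states of full-RSB spherical spin glasses, \emph{Comm. Pure Appl. Math.} 74 (2021).

\end{thebibliography}

\end{document}
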